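# Lipschitz and sharp Hölder regularity for the fractional $p$-Laplacian on homogeneous groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Novello and Vassilev proved a Harnack inequality, and Hölder continuity with an unspecified exponent, for the fractional $p$-Laplace equation on a homogeneous group when $sp<Q$. We determine the optimal exponent on every homogeneous group, for all $0<s<1$ and $1<p<\infty$. For data in $L^q$ it is $(sp-Q/q)/(p-1)$ when this number is less than one, and solutions are Lipschitz when it exceeds one. Morrey measures are allowed as data. Solutions of the homogeneous equation are Lipschitz for all $s$ and $p$, and are $C^{1,\gamma}$ when $sp<p-2$. The results for $sp\le p-2$ appear to be new even in $\mathbb R^n$.

## 1. Introduction

### 1.1. Setting

Let $G$ be a homogeneous group in the sense of [FS], not necessarily stratified. Its Lie algebra has a basis $X_1,\dots,X_n$ on which the dilations act by $\delta_rX_j=r^{d_j}X_j$, where $1=d_1\le\dots\le d_n$. We identify $X_j$ with a left-invariant vector field, and put $Q=\sum d_j$.

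As in [NV], fix a homogeneous norm $|\cdot|$ that is smooth away from the identity $e$ and satisfies $|x^{-1}|=|x|$ and $|xy|\le|x|+|y|$. Balls $B_r(x)$ and Hölder spaces refer to the left-invariant distance $d=d(x,y)=|y^{-1}x|$, and $B_r=B_r(e)$. We write $\|x\|$ for the Euclidean norm of $\log x$. On bounded sets,
$$c|x|^{d_n}\le\|x\|\le C|x|.$$

Throughout, $0<s<1$ and $1<p<\infty$. Put
$$J(t)=|t|^{p-2}t,\qquad K(x,y)=d(x,y)^{-Q-sp},\qquad Dv(x,y)=v(x)-v(y),$$
$$T(u)=\int_G\frac{|u(y)|^{p-1}}{(1+|y|)^{Q+sp}}\,dy .$$
Let $\mu$ be a signed Radon measure on an open set $\Omega$, extended by zero. We say that $Lu=\mu$ in $\Omega$ if $u\in W^{s,p}_{\rm loc}(\Omega)$, $T(u)<\infty$, and
$$\iint_{G\times G}J(Du)\,D\varphi\,K\,dx\,dy=\int\varphi\,d\mu\qquad\text{for all }\varphi\in C_c^\infty(\Omega).$$
For $\theta>0$ define
$$[\mu]_\theta=\sup_{x\in G,\ 0<r\le1}\frac{|\mu|(B_r(x))}{r^{\,Q-sp+\theta(p-1)}},\qquad \mathcal A=\big(T(u)+[\mu]_\theta\big)^{1/(p-1)}.$$
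If $F\in L^q$, with $1\le q\le\infty$ and $q>Q/(sp)$, then Hölder's inequality gives
$$[F\,dx]_{\theta_q}\le C\|F\|_{L^q},\qquad\text{where }\ \theta_q=\frac{sp-Q/q}{p-1}.\tag{1.1}$$

### 1.2. Previous results

**Groups.** Hölder continuity and Harnack's inequality on the Heisenberg group were proved in [MPPP, PP], following Di Castro, Kuusi and Palatucci [DKP]. Novello and Vassilev [NV, Theorems 1.1–1.3] proved local boundedness, Harnack's inequality and Hölder continuity on every homogeneous group, for $sp<Q$ and $F\in L^q$ with $q>Q/(sp)$. For doubling metric measure spaces see Schleef [Sc] and, for an operator defined by extension, [CGKS]. The Hölder exponents in these works are limited by a small, non-explicit De Giorgi exponent. We know of no Lipschitz estimate or optimal exponent for $L$ with $p\ne2$ on a non-commutative group.

**Euclidean space** ($Q=n$).

- Brasco, Lindgren and Schikorra [BLS] and Garain and Lindgren [GL] obtained every exponent below $\min\{\theta_q,1\}$.
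- Biswas and Topp [BT] reached the endpoint for $q=\infty$ and $sp\ne p-1$. See [DN, SS] for endpoint results with $q<\infty$, and [Xi] for $sp=p-1$.
- For $Lu=0$, Biswas and Sen [BS] proved Lipschitz continuity when $sp>p-2$. For $sp\le p-2$ their exponents are limited by $sp/(p-2)$.
- Giovagnoli, Jesus and Silvestre [GJS] proved $C^{1,\gamma}$ regularity for $p\ge2$ and $sp>p-2$; see [GJ] for nonzero data. Zhang [Zh] treated bounded solutions for $p<2$ and $sp>p-1$.

### 1.3. Results

Constants depend only on $G$, its norm, $s$, $p$ and the exponents in the statement concerned.

**Theorem 1.** *Let $\theta>0$, $\theta\ne1$, and let $Lu=\mu$ in $B_2$ with $[\mu]_\theta<\infty$. Then $u$ has a continuous representative in $B_2$, and*
$$|u(x)-u(y)|\le C\mathcal A\,d(x,y)^{\min\{\theta,1\}}\qquad(x,y\in B_1).$$
*In particular, solutions of $Lu=0$ are locally Lipschitz for all $0<s<1$ and $1<p<\infty$.*

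**Theorem 2.** *Let $p>2$, let $Lu=0$ in $B_2$, and let $x,y\in B_1$.*

*(a) If $sp<p-1$, then $|u(x)-u(y)|\le C\mathcal A\,\|y^{-1}x\|$. Thus $u$ is locally Lipschitz even for the Euclidean distance.*

*(b) If $sp<p-2$, then $u\in C^1(B_2)$. For every $\gamma\in(0,1]$ with $\gamma<p-2-sp$,*
$$|X_ju(x)-X_ju(y)|\le C\mathcal A\,d(x,y)^\gamma\qquad(1\le j\le n).$$

**Corollary 3 (optimal exponent).**

*(a) Let $Lu=F\in L^q_{\rm loc}$, with $q$ as in (1.1). If $\theta_q<1$, then $u\in C^{\theta_q}_{\rm loc}$, and no larger exponent holds in general. If $\theta_q>1$, then $u$ is locally Lipschitz.*

*(b) Let $Lu=\mu\ge0$ in $\Omega$, and let $0<\theta<\min\{1,sp/(p-1)\}$. Then $u\in C^\theta_{\rm loc}(\Omega)$ if and only if $[\mu|_E]_\theta<\infty$ for every compact $E\subset\Omega$.*

**Corollary 4 (Harnack inequality with constant tending to one).** *In Theorem 1, suppose that $u\ge0$ in $B_2$, and put $\alpha=\min\{\theta,1\}$. Then for $0<r\le1/2$,*
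$$\sup_{B_r}u\le(1+Cr^\alpha)\inf_{B_r}u+Cr^\alpha\big(T(u_-)+[\mu]_\theta\big)^{1/(p-1)}.$$

Taking $r=1/2$ and rescaling gives the usual Harnack inequality with a tail term. Corollary 3(b) is a nonlocal analogue of a theorem of Kilpeläinen and Zhong [KZ].

Compared with [NV], these results give the optimal exponent, remove the restriction $sp<Q$, and enlarge the class of data. In $\mathbb R^n$, they remove the restriction $sp>p-2$ from the Lipschitz theorem of [BS]. Together with [GJS], Theorem 2(b) gives $C^{1,\gamma}$ regularity in $\mathbb R^n$ for all $p\ge2$ with $sp\ne p-2$. When $sp<p-3$ it gives $C^{1,1}$ regularity.

For $\theta=1$, Theorem 1 gives every exponent below one, and Lipschitz continuity can fail [BLS, Example 1.6]. We do not prove continuity of the gradient for $sp\ge p-2$. We make no claim of uniformity as $s\to1$.

### 1.4. Method

Left translates $u(ax)$ solve the translated equation, while regularity is measured by the right increments $u(xa)-u(x)$. The two kinds of translation differ by a commutator of higher weight.

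Proposition 9 shows that an increment in one direction is at most half of a nearby doubled increment, plus increments of higher weight, plus a power-small error. Its proof counts the small balls on which the increment is too large and shows that there are none. We then argue by downward induction on the weights. Such an induction appears for local equations in Capogna [Ca]. The halving inequality plays the role of the concavity step in the Ishii–Lions method [BT] and in the coupling of Luo and Wang [LW].

Theorem 2 uses a different mechanism. For $p>2$, long-range interactions give a positive zeroth-order term in the equation for $u(ax)-u(x)$. When $sp<p-1$, this term absorbs the localization error.

## 2. De Giorgi estimates with Morrey data

This section adapts the methods of [DKP, Co]. We include proofs because we need measure data and the case $sp\ge Q$.

We use three standard facts. First,
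$$|J(\xi)-J(\xi')|\asymp(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|.\tag{2.1}$$
Second, if $Lu=\mu$, $0<r\le1$, $\ell>0$ and $k\in\mathbb R$, then $v(x)=\pm(u(x_0\delta_rx)-k)/\ell$ solves $Lv=\mu'$, where
$$\mu'(E)=\pm\ell^{1-p}r^{sp-Q}\mu(x_0\delta_rE),\qquad[\mu']_\theta\le(r^\theta/\ell)^{p-1}[\mu]_\theta.\tag{2.2}$$
Third, we use the *iteration lemma* [GG, Lemma 1.1]. If $S\ge0$ is bounded on $[t_0,t_1]$ and $S(t)\le\frac12S(t')+A(t'-t)^{-m}$ for all $t<t'$, then $S(t_0)\le C_mA(t_1-t_0)^{-m}$.

Write $[v]^p=\iint|Dv|^pK$ and $W=W^{s,p}(G)$, with $\|v\|_W^p=[v]^p+\|v\|_p^p$. Put $\beta=\min\{\theta(p-1),sp/2\}$.

**Lemma 5.** *Let $[\mu]_\theta\le1$, $\nu=|\mu|+dx$ and $v\in W$. Then $\nu$-almost every point is a Lebesgue point of $v$. There is $\epsilon_0>0$ such that the Lebesgue representative satisfies, for $0<\rho\le1$,*
$$\int|v|^pd\nu\le C\rho^\beta[v]^p+C\rho^{\beta-sp}\|v\|_p^p,\qquad\int|v|^pd\nu\le C|\{v\ne0\}|^{\epsilon_0}\|v\|_W^p.\tag{2.3}$$

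*Proof.* We have $\nu(B_\rho(x))\le C\rho^{Q-sp+\beta}$. Let $v_\rho(x)$ be the mean of $v$ on $B_\rho(x)$, and let $o_\rho(x)^p$ be the mean of $|Dv|^p$ on $B_\rho(x)^2$. Fubini's theorem gives $\int o_\rho^p\,d\nu\le C\rho^\beta[v]^p$.

Hence $\Sigma=\sum_{i\ge0}o_{2^{-i}\rho}$ has $L^p(\nu)$ norm at most $C\rho^{\beta/p}[v]$. Every $x$ with $\Sigma(x)<\infty$ is a Lebesgue point, and $|v(x)-v_\rho(x)|\le C\Sigma(x)$.

With $m=|\{v\ne0\}|$, Hölder's inequality and Fubini's theorem give
$$\int|v_\rho|^pd\nu\le C\min\{1,m\rho^{-Q}\}^{p-1}\rho^{\beta-sp}\|v\|_p^p.$$
This proves the first inequality. For the second, take $\rho=\min\{1,m^{(p-1)/(Q(p-1)+sp)}\}$. ∎

Left translations act continuously and isometrically on $W$, so mollifications converge in $W$. Consequently, any $\varphi\in W$ with compact support in $\Omega$ is an admissible test function, provided that $[\mu]_\theta<\infty$ or that $\varphi$ is continuous.

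**Lemma 6.** *Let $\frac12\le t<t'\le3$, and let $Lu=\mu$ near $\overline{B_{t'}}$. Assume that $[\mu]_\theta<\infty$ or that $u$ is continuous there. Let $z=(u-k)_+$. Let $0\le\eta\le1$ be $2/(t'-t)$-Lipschitz, equal to $1$ on $B_t$, and zero outside $B_{(t+t')/2}$. Then*
$$c\|\eta z\|_W^p+c\,T\big((k-u)_+\big)\int_{B_t}z\le\frac C{(t'-t)^{Q+p}}\int_{B_{t'}}\big(z^p+T(z)z\big)+\int\eta^pz\,d\mu.$$

*Proof.* Test with $\eta^pz$. On $B_{t'}^2$ we have
$$J(Du)D(\eta^pz)\ge c|D(\eta z)|^p+c\,(\eta^pz)(x)\,(k-u(y))_+^{p-1}-C\big(z(x)^p+z(y)^p\big)|D\eta|^p.$$
This is immediate if $z(x)z(y)=0$. Otherwise $Du=Dz$, and by symmetry we may assume $\eta(x)\ge\eta(y)$. Write $D(\eta^pz)=\eta(x)^pDz+z(y)D(\eta^p)$, use $|D(\eta^p)|\le p\eta(x)^{p-1}|D\eta|$, and apply Young's inequality.

If $(\eta z)(x)>0$ and $y\notin B_{t'}$, then
$$J(Du)\ge(k-u(y))_+^{p-1}-z(y)^{p-1},\qquad d(x,y)\ge c(t'-t)(1+|y|).$$
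Also $d(x,y)\le3(1+|y|)$ for all $y$. Integrate these inequalities. The part of $\|\eta z\|_W^p$ not yet accounted for is at most $C(t'-t)^{-sp}\int_{B_{t'}}z^p$. ∎

If $u$ is continuous and $Lu=\mu\ge0$ in $B_2$, then
$$\mu(B_1)\le C\Big(\sup_{B_2}|u|^{p-1}+T(u)\Big).\tag{2.4}$$
To see this, normalize the bracket to be at most $1$, and apply Lemma 6 to $-u$ with $k=-2$, $t=1$, $t'=3/2$.

**Lemma 7.** *For every $C_0$ there is $\varepsilon_1>0$ with the following property. If $Lu=\mu$ in $B_2$, $[\mu]_\theta\le1$, $T(u_+)\le C_0$ and $\int_{B_1}u_+^p\le\varepsilon_1$, then $u\le1$ a.e. in $B_{1/2}$.*

*Proof.* Put $t_i=\frac12+2^{-i-2}$, $z_i=(u-1+2^{-i})_+$ and $Y_i=\int_{B_{t_i}}z_i^p\,d\nu$. We have
$$z_{i+1}^p+z_{i+1}+\mathbf 1_{\{z_{i+1}>0\}}\le C2^{ip}z_i^p.$$
Lemma 6 and the second inequality in (2.3) therefore give $Y_{i+1}\le C^{i+1}Y_i^{1+\epsilon_0}$. Thus $Y_i\to0$ if $Y_0$ is small enough.

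Lemma 6 with $k=0$, $t=3/4$, $t'=1$, together with (2.3), gives $\|\eta u_+\|_W^p\le C+C\|\eta u_+\|_W$. So $\|\eta u_+\|_W\le C$. The first inequality in (2.3) now gives $Y_0\le C\rho^\beta+C\rho^{-sp}\varepsilon_1$. Choose $\rho$, and then $\varepsilon_1$, small. ∎

**Proposition 8.** *Let $Lu=\mu$ in $B_2$, with $[\mu]_\theta<\infty$.*

*(i) $\sup_{B_t}|u|\le C_t\mathcal A$ for every $t<2$.*

*(ii) If $u\ge0$ in $B_2$, then $\mathcal A\le C\inf_{B_{1/2}}u+C(T(u_-)+[\mu]_\theta)^{1/(p-1)}$.*

*(iii) $u\in C^{\gamma_0}_{\rm loc}(B_2)$ for some $\gamma_0>0$ independent of $u$ and $\mu$.*

*Proof.* (i) Lemma 7 gives $\sup_{B_{1/2}}|u|\le C(\|u\|_{L^p(B_1)}+\mathcal A)$. By rescaling, $S(t)=\sup_{B_t}|u|$ is finite for $t<2$, and
$$S(t)\le C(t'-t)^{-C}\big(S(t')^{1/p}\mathcal A^{1-1/p}+\mathcal A\big)\qquad(t<t'<2).$$
Apply Young's inequality and the iteration lemma.

(ii) Normalize so that $\inf_{B_{1/2}}u+(T(u_-)+[\mu]_\theta)^{1/(p-1)}<1$. Then $v=2-u$ satisfies $v\le2$ in $B_2$, $T(v_+)\le C$ and $\sup_{B_{1/2}}v>1$. Lemma 7 forces $\int_{B_1}v_+\ge c$. Lemma 6 for $v$, with $k=0$, $t=1$, $t'=3/2$, then gives $T((u-2)_+)\le C$. Hence $\mathcal A\le C$.

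(iii) By (i) and rescaling, assume $|u|\le1$ in $B_2$ and $\mathcal A\le1$. Fix $x_0\in B_1$. Put $r_i=4^{-i}r_0$ and $\ell_i=4^{-i\gamma_0}$, where $r_0\le1/2$ and $\gamma_0\le\beta/(p-1)$ will be small. We construct nested intervals $I_i$ of length $2\ell_i$ that contain the essential range of $u$ on $B_{2r_i}(x_0)$. Start with $I_0=[-1,1]$.

Given $I_0,\dots,I_i$, consider the two functions
$$\frac{u(x_0\delta_{r_i}x)-\min I_i}{\ell_i},\qquad\frac{\max I_i-u(x_0\delta_{r_i}x)}{\ell_i}.$$
Both are nonnegative on $B_2$. One of them, call it $v$, is at least $1$ on half of $B_1$, so $T(v)\ge c$. Nestedness gives $v_-(x)\le2((2|x|)^{\gamma_0}-1)$ when $|x|\ge2$ and $x_0\delta_{r_i}x\in B_2$. With (2.2), this yields
$$T(v_-)+[\mu']_\theta\le C\int_{|x|\ge2}\frac{((2|x|)^{\gamma_0}-1)^{p-1}}{|x|^{Q+sp}}\,dx+Cr_i^\beta\ell_i^{1-p}.$$
The right side tends to zero with $\gamma_0$ and $r_0$, uniformly in $i$. So (ii) gives $v\ge c_*$ on $B_{1/2}$, with $c_*\in(0,1)$ independent of $\gamma_0$. If also $2-c_*\le2\cdot4^{-\gamma_0}$, we obtain $I_{i+1}$. ∎

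By Proposition 8, rescaling and covering, it suffices to prove our interior estimates on $B_1$ under the normalization
$$Lu=\mu\text{ in }B_4,\quad u\text{ continuous and }|u|\le1\text{ in }B_4,\quad T(u)\le1,\quad[\mu]_\theta\le1.\tag{N}$$
Each such estimate then holds on all compact subsets of the domain of a solution.

## 3. The halving inequality

### 3.1. The equation for a difference

Fix a smooth $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $\Lambda>0$, split $K$ into a near part $K^\Lambda=\chi(d/\Lambda)K$ and a far part $K_\Lambda=K-K^\Lambda$. If $d(x,x')\le\Lambda/4$, the triangle inequality gives
$$|K_\Lambda(x',y)-K_\Lambda(x,y)|\le C\,d(x,x')\,d(x,y)^{-Q-sp-1}\mathbf 1_{\{d(x,y)\ge\Lambda/2\}}.\tag{3.1}$$

Let $LU=\mu'$ in $\Omega$ and $a\in G$. Put
$$V(x)=U(ax),\qquad w=V-U,\qquad\mathcal F_\Lambda(x,t)=2\int J(t-U(y))K_\Lambda(x,y)\,dy.$$
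The function $\mathcal F_\Lambda$ is nondecreasing in $t$. Suppose that $\varphi$ and $\varphi(a^{-1}\cdot)$ are test functions in $\Omega$. Subtracting the two weak formulations gives
$$\iint I+\int\big[\mathcal F_\Lambda(ax,V(x))-\mathcal F_\Lambda(x,U(x))\big]\varphi(x)\,dx=\int\big[\varphi(a^{-1}x)-\varphi(x)\big]d\mu'(x),\tag{3.2}$$
where
$$I=[J(DV)-J(DU)]\,D\varphi\,K^\Lambda.$$

Suppose that $\varphi=(w-k-\psi)_+$ at both $x$ and $y$, for a constant $k$ and a function $\psi$. Then $D\varphi=t(Dw-D\psi)$ for some $t\in[0,1]$, while $J(DV)-J(DU)$ has the sign of $Dw$. So $I(x,y)<0$ forces $Dw$ to lie between $0$ and $D\psi$. Therefore
$$I(x,y)<0\quad\Longrightarrow\quad|Dw|\le|D\psi|\ \text{ and }\ |D\varphi|\le|D\psi|.\tag{3.3}$$

### 3.2. Directional increments

Scale the basis so that $|\exp X_j|=1$, and put $a_j(r)=\exp(r^{d_j}X_j)$. Then
$$|a_j(r)|=r,\qquad a_j(r)^2=a_j(2^{1/d_j}r).$$
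Let $G_0=G$ and $G_j=\exp\operatorname{span}\{X_i:d_i>d_j\}$ for $j\ge1$. The bracket $[X_i,X_j]$ has weight $d_i+d_j$. Hence $G_j$ is normal and $\exp(\mathbb RX_j)$ is central modulo $G_j$:
$$a^{-1}x^{-1}ax\in G_j\qquad\text{for }a\in\exp(\mathbb RX_j),\ x\in G.\tag{3.4}$$

Define
$$\Delta_j(x,r)=\max_\pm\big|u\big(x\,a_j(r)^{\pm1}\big)-u(x)\big|,$$
$$\Theta_j(x,R)=\sup\{|u(yh)-u(y)|:y\in B_R(x),\ h\in G_j,\ |h|\le R\}.$$
Coordinates of the second kind are global on $G_j$ [CG, §1.2]. By homogeneity and compactness, each $h\in G_j$ is therefore an ordered product $\prod_{d_i>d_j}a_i(r_i)^{\pm1}$ with $r_i\le C|h|$. Thus, for $0\le j\le n$,
$$\Theta_j(x,R)\le\sum_{i:\,d_i>d_j}\ \sup\{\Delta_i(y,r):y\in B_{C_1R}(x),\ r\le C_1R\},\tag{3.5}$$
where $d_0=0$ and $C_1\ge1$ depends only on $G$ and its norm.

### 3.3. The main estimate

Let $0<\gamma\le\alpha\le1$. Call $(\gamma,\alpha)$ *admissible* if

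- $\alpha(p-2)<sp$, and
- $\alpha(p-1)<sp$ or $\gamma>s$.

Put $\Phi(t)=\max\{t^\gamma,t^\alpha\}$.

**Proposition 9.** *For each admissible pair there are $\kappa>0$, $P>1$ and $C$ with the following property. Assume (N). Let $\omega:(0,\infty)\to(0,\infty)$ satisfy $\omega(1)\ge1$ and $\omega(t\rho)\le\Phi(t)\omega(\rho)$ for all $t,\rho>0$. Let $r>0$, $\lambda\ge1$, $R=\lambda^Pr$ and $B_{3R}(x_0)\subset B_2$. Suppose that*
$$|u(x)-u(y)|\le\omega(d(x,y))\quad\text{for distinct }x\in B_R(x_0),\ y\in B_4,\qquad r^\theta\le\lambda^{-P}\omega(r).\tag{3.6}$$
*Then, for $1\le j\le n$,*
$$\Delta_j(x_0,r)\le\frac12\sup_{x\in B_R(x_0)}\Delta_j(x,2^{1/d_j}r)+\Theta_j(x_0,R)+C\lambda^{-\kappa}\omega(r).$$

*Proof.* Since $\Delta_j(x_0,r)\le\omega(r)$, we may assume that $\Theta_j(x_0,R)\le\omega(r)$, and that $\lambda$ exceeds any fixed constant. Note that $R\le1$ and $\omega(r)\ge r^\alpha$.

By admissibility, $b=sp+1-\alpha(p-1)$ is positive. Fix $\sigma\in(0,1)$ with $\sigma<sp-\alpha(p-2)_+$, and an integer $m>2Q/\sigma$. Put
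$$\Lambda=\lambda^{2+2/b},\quad P=3+\frac2b+\frac1{p-1},\quad E=\max\{2,p\}+\frac{2Q}\gamma,\quad\kappa=\frac\sigma{2E},\quad\tau=\lambda^{-\kappa}.$$
For large $\lambda$ we have $1+2m\lambda\le\Lambda/4$ and $10\Lambda\le\lambda^P$.

**Step 1: rescaling.** The function $U(x)=u(x_0\delta_rx)/\omega(r)$ solves $LU=\mu'$ in $\Omega=\{x:x_0\delta_rx\in B_4\}$. By (2.2) and (3.6), $[\mu']_\theta\le\lambda^{-1}$.

Let $x\in B_{10\Lambda}$. For $y\in\Omega$ we have $|DU|\le\Phi(d)$. Points $y\notin\Omega$ have $d(x,y)\ge2/r$, and (N) gives
$$\int_{G\setminus\Omega}|DU|^{p-1}K\,dy\le Cr^{sp}\omega(r)^{1-p}\le Cr^{b-1}.$$
Since $r\le1/\Lambda$, it follows that
$$\int_{d(x,y)\ge\Lambda/2}|DU|^{p-1}d^{-Q-sp-1}\,dy\le C\Lambda^{-b}+Cr^b\le C\lambda^{-2}.\tag{3.7}$$
We also have
$$\iint_{B_2(x)^2}|DU|^pK\le C\qquad(x\in B_\Lambda).\tag{3.8}$$
If $\gamma>s$, this follows from $|DU|\le\Phi(d)$. Otherwise $b>1$. In that case the preceding bounds give $T(U(x\,\cdot)-U(x))\le C$. Then (3.8) follows from Lemma 6 for $U(x\,\cdot)$, with $t=2$, $t'=3$ and $k=U(x)-3$.

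**Step 2: the difference.** Let $a=\exp(\pm X_j)$, and use the notation of §3.1. For $x\in B_{4\Lambda}$, (3.4) gives $ax=xah$ with $h\in G_j$ and $|h|\le10\Lambda$. Hence
$$\big|w(x)-\big(U(xa)-U(x)\big)\big|\le\Theta_j(x_0,R)/\omega(r)\le1.$$
Put
$$k_0=\frac1{\omega(r)}\Big(\frac12\sup_{B_R(x_0)}\Delta_j(\cdot,2^{1/d_j}r)+\Theta_j(x_0,R)\Big).$$
Since left translations are isometries, we obtain
$$|w|\le2\ \text{ and }\ |Dw|\le2\Phi(d)\ \text{ on }B_{4\Lambda},\qquad w(x)+w(xa)\le2k_0\ \text{ for }x\in B_\Lambda.\tag{3.9}$$

For $0\le i\le m$ define
$$k_i=k_0+i\tau,\qquad S_i=\{x:|x|\le(m-i)\lambda,\ w(x)>k_i\}.$$
Let $N_i$ be the largest cardinality of a subset of $S_i$ whose points have mutual distances at least $1$. Then $S_i$ is covered by $N_i$ unit balls centred in $S_i$, and $N_0\le C\lambda^Q$. We claim that
$$N_{i+1}\le C\lambda^{-\sigma/2}N_i\qquad(0\le i<m).\tag{3.10}$$

To prove this, let
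$$\psi(x)=\min\Big\{2,\ \frac4\lambda\big(|x|-(m-i-1)\lambda-1\big)_+\Big\}.$$
Use (3.2) with $\varphi=(w-k_i-\psi)_+$ on $B_{4\Lambda}$, extended by zero. By (3.9), $0\le\varphi\le2$ and $\{\varphi>0\}\subset S_i$, so $\varphi$ is an admissible test function. If $I(x,y)\ne0$, then one of $x,y$ lies in $S_i$ and both lie in $B_{3\Lambda}$.

**Step 3: upper bound for $\iint I_+$.** By (3.3) and (2.1),
$$I_-\le C\big(|D\psi|^p+\mathbf 1_{\{p>2\}}|DU|^{p-2}|D\psi|^2\big)K.$$
We have $|D\psi|\le4\min\{1,d/\lambda\}$. Using Young's inequality when $d<1$, we obtain
$$I_-\le\begin{cases}C\lambda^{-1}\big(|DU|^p+d^p\big)K,&d<1,\\[2pt] C\lambda^{-\sigma}d^{\,\alpha(p-2)_++\sigma}K,&d\ge1.\end{cases}$$
Cover $S_i$ by $N_i$ unit balls. By (3.8) and the choice of $\sigma$,
$$\iint I_-\le C\lambda^{-\sigma}N_i.$$

On $S_i$ we have $V>U$ and $d(ax,x)\le1+2m\lambda$. By monotonicity, (3.1) and (3.7),
$$\mathcal F_\Lambda(ax,V(x))-\mathcal F_\Lambda(x,U(x))\ge\mathcal F_\Lambda(ax,U(x))-\mathcal F_\Lambda(x,U(x))\ge-C\lambda^{-1}.$$
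The right side of (3.2) is at most $2|\mu'|(S_i)+2|\mu'|(aS_i)\le4\lambda^{-1}N_i$. Altogether,
$$\iint I_+\le C\lambda^{-\sigma}N_i.\tag{3.11}$$

**Step 4: lower bound for $\iint I_+$.** Let $x_1\in S_{i+1}$. Then $w(x_1)>k_i+\tau$, and (3.9) gives $w(x_1a)<k_i-\tau$. Put $\rho=(\tau/4)^{1/\gamma}\le1/4$. For $x\in B_\rho(x_1)$ and $y\in B_\rho(x_1a)$, we have $\psi(x)=0$, and (3.9) gives
$$\varphi(x)\ge\tau/2,\qquad\varphi(y)=0,\qquad Dw\ge\tau.$$
Also $d(x,y)\le2$ and $|DU|,|DV|\le2$. By (2.1), $I(x,y)\ge c\tau^{\max\{2,p\}}$.

As $x_1$ ranges over a $1$-separated set, the balls $B_\rho(x_1)$ are disjoint. Hence
$$\iint I_+\ge c\tau^EN_{i+1}=c\lambda^{-\sigma/2}N_{i+1}.$$
With (3.11), this proves (3.10).

**Step 5: conclusion.** By (3.10), $N_m\le C\lambda^{Q-m\sigma/2}<1$ for large $\lambda$. So $S_m$ is empty, which means
$$U(a)-U(e)=w(e)\le k_0+m\lambda^{-\kappa}.$$
Apply this to $\pm u$ and to both choices of $a$, and multiply by $\omega(r)$. ∎

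## 4. Hölder and Lipschitz estimates

**Proposition 10.** *Assume (N). If $0<\alpha<1$, $\alpha\le\theta$ and $\alpha(p-2)<sp$, then $[u]_{C^\alpha(B_1)}\le C$.*

*Proof.* Suppose first that all solutions are known to lie in $C^\gamma_{\rm loc}$, for some $\gamma$ such that $(\gamma,\alpha)$ is admissible. For $0<\varepsilon<1$ and $1\le t\le2$, put
$$\phi(\rho)=\rho^\alpha+\varepsilon\rho^\gamma,\qquad N(t)=\sup_{x\in B_t,\ y\in B_4,\ y\ne x}\frac{|u(x)-u(y)|}{\phi(d(x,y))}<\infty.$$
Call $\xi>0$ *good for $j$* if there is $M\ge1$, independent of $u$, $\varepsilon$ and $t$, such that
$$\Delta_j(x,r)\le\xi\,(N(t)+M)\,\phi(r)\qquad\text{whenever }B_{Mr}(x)\subset B_t.$$
This condition persists when $M$ is increased, and $\xi=1$ is good. Let $\xi_j$ be the infimum of the numbers that are good for $j$. We show by downward induction that $\xi_j=0$.

Assume that $\xi_i=0$ for $i>j$. Let $\xi$ be good for $j$, with constant $M$, and fix $\lambda\ge1$. Put $\omega=(N(t)+M')\phi$, where $M'\ge3\lambda^P+2M$, and suppose that $B_{M'r}(x)\subset B_t$. The hypotheses of Proposition 9 hold at $x$, since $r^\theta\le r^\alpha\le\lambda^{-P}\omega(r)$.

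Apply (3.5), using the number $\lambda^{-\kappa}/(nC_1\lambda^P)$, which is good for every $i>j$. For large $M'$ this gives $\Theta_j(x,\lambda^Pr)\le\lambda^{-\kappa}\omega(r)$. Also $\phi(2^{1/d_j}r)\le2^\alpha\phi(r)$. Proposition 9 therefore gives
$$\Delta_j(x,r)\le\big(2^{\alpha-1}\xi+(C+1)\lambda^{-\kappa}\big)\omega(r).$$
So the number in parentheses is good for $j$. Letting $\lambda\to\infty$ and $\xi\downarrow\xi_j$ gives $\xi_j\le2^{\alpha-1}\xi_j$. Hence $\xi_j=0$.

Now use (3.5) with $j=0$. There is $M$ such that, for $1\le t<t'\le2$,
$$|u(x)-u(y)|\le\tfrac12(N(t')+M)\,\phi(d(x,y))\qquad\text{if }x\in B_t\text{ and }Md(x,y)\le t'-t.$$
For the remaining pairs use $|u|\le1$. This gives
$$N(t)\le\tfrac12N(t')+C(t'-t)^{-1}.$$
By the iteration lemma, $N(1)\le C$, independently of $\varepsilon$. Let $\varepsilon\to0$.

It remains to choose $\gamma$. If $\alpha(p-1)<sp$, take $\gamma=\min\{\gamma_0,\alpha\}$, using Proposition 8(iii). Otherwise $\alpha\ge sp/(p-1)>s$. Choose $\gamma\in(s,sp/(p-1))$. The case just proved shows that solutions lie in $C^\gamma_{\rm loc}$, and $(\gamma,\alpha)$ is admissible. ∎

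**Proposition 11.** *Assume (N), $\theta>1$ and $sp>p-2$. Then $|u(x)-u(y)|\le Cd(x,y)$ on $B_1$.*

*Proof.* Fix $\gamma\in(s,1)$, and take $\kappa$ and $P$ from Proposition 9 for the admissible pair $(\gamma,1)$. For every $\epsilon\in(0,1-\gamma)$, Proposition 10 gives
$$|u(x)-u(y)|\le\omega(d(x,y))\quad(x\in B_2,\ y\in B_4),\qquad\omega(\rho)=C_\epsilon\rho^{1-\epsilon},$$
where $C_\epsilon\ge1$. This $\omega$ is allowed in Proposition 9, and $\kappa$ and $P$ do not depend on $\epsilon$.

Put $t_j=1+j/(n+1)$. We prove by downward induction that there are $\epsilon_j,\rho_j>0$ with
$$\Delta_j(x,r)\le Cr^{\min\{d_j,\,1+\epsilon_j\}}\qquad(x\in B_{t_j},\ r\le\rho_j).\tag{4.1}$$

Assume (4.1) for all indices greater than $j$, and put $t'=(t_j+t_{j+1})/2$. Only indices with $d_i>1$ occur in (3.5). So there is $\epsilon'>0$ such that $\Theta_j(x,R)\le CR^{1+\epsilon'}$ for $x\in B_{t'}$ and small $R$.

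Choose $\zeta\in(0,1)$ so small that
$$\zeta\le\theta-1,\qquad(1-\zeta)(1+\epsilon')>1,\qquad\epsilon:=\frac{\kappa\zeta}{2P}<1-\gamma.$$
Apply Proposition 9 with $\lambda=r^{-\zeta/P}$, so that $R=r^{1-\zeta}$. Condition (3.6) holds because $r^\theta\le r^{1+\zeta}\le\lambda^{-P}\omega(r)$. Moreover $\lambda^{-\kappa}\omega(r)=C_\epsilon r^{1+\epsilon}$. Hence, for some $\epsilon_j>0$, all $x\in B_{t'}$ and all small $r$,
$$\Delta_j(x,r)\le\frac12\sup_{B_{r^{1-\zeta}}(x)}\Delta_j(\cdot,2^{1/d_j}r)+Cr^{1+\epsilon_j}.\tag{4.2}$$
Decrease $\epsilon_j$ if necessary so that $1+\epsilon_j\ne d_j$.

Starting from $x\in B_{t_j}$, iterate (4.2) along $r_l=2^{l/d_j}r$ until $r_l$ exceeds $\rho_j$. The centres move by at most $\sum_{r_l\le\rho_j}r_l^{1-\zeta}\le C\rho_j^{1-\zeta}$. They therefore stay in $B_{t'}$ if $\rho_j$ is small. At the last step use $\Delta_j\le2$. Since $2^{-l}=(r/r_l)^{d_j}$, we obtain
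$$\Delta_j(x,r)\le Cr^{d_j}\Big(1+\sum_{r_l\le\rho_j}r_l^{1+\epsilon_j-d_j}\Big)\le Cr^{\min\{d_j,\,1+\epsilon_j\}}.$$
This proves (4.1). All exponents in (4.1) are at least $1$, so (3.5) with $j=0$ completes the proof. ∎

## 5. Proof of Theorem 2

In this section $p>2$ and $sp<p-1$. Put $\alpha=sp/(p-1)<1$, so that
$$\alpha(p-2)+1-sp=1-\alpha>0.\tag{5.1}$$
The symbols $\nabla$ and $C^k$, for integer $k$, refer to Euclidean derivatives in exponential coordinates. On bounded sets these are controlled by left-invariant derivatives. Derivatives of the kernel can therefore be estimated by homogeneity. This is the only section that uses smoothness of the norm.

We first treat solutions whose oscillation is bounded below. It is essential that the estimate involves only an arbitrarily small power of the tail.

**Lemma 12.** *Let $LU=0$ and $|U|\le1$ in $B_1$. Suppose that $\operatorname{osc}_{B_{1/8}}U\ge c_0>0$ and $T(U)\le T_0$, where $T_0\ge1$. Then for every $\epsilon>0$,*
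$$|U(x)-U(y)|\le C_\epsilon T_0^\epsilon\,\|y^{-1}x\|\qquad(x,y\in B_{1/8}).$$
*If $sp<p-2$ and $\gamma$ is as in Theorem 2(b), then $U\in C^1(B_{1/16})$ and $\|X_jU\|_{C^\gamma(B_{1/16})}\le C_\epsilon T_0^\epsilon$. The constants may depend on $c_0$.*

*Proof.* **Step 1: the exterior contribution.** Define
$$b=1+\int_{|y|\ge1}\frac{|U(y)|^{p-2}}{|y|^{Q+sp}}\,dy,\qquad g(x)=\int_{|y|\ge1}J(U(y))K(x,y)\,dy,$$
$$M_k(t)=1+b^{-1}\|g\|_{C^k(B_t)},\qquad H=M_2(3/4).$$
Differentiation under the integral gives $M_k(7/8)\le C_kT_0$. We claim that
$$H\le C_\epsilon T_0^\epsilon\qquad\text{for every }\epsilon>0.\tag{5.2}$$

The function $\bar U=U\mathbf 1_{B_1}$ is bounded by $1$ on $G$. It solves $L\bar U=f$ in $B_{7/8}$, where
$$f(x)=2\int_{|y|\ge1}\big[J(U(x))+J(U(y)-U(x))\big]K(x,y)\,dy.$$
By (2.1), $|f-2g|\le Cb$ on $B_{7/8}$.

Let $3/4\le t<t'\le7/8$. Within this step, constants may depend on $t$ and $t'$. Put
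$$\vartheta=\frac{sp}{1+sp},\qquad\rho=\frac{t'-t}2\,M_1(t')^{-1/(1+sp)}.$$
For $x\in B_t$, we have on $B_{2\rho}(x)$
$$|f-2g(x)|\le Cb\big(1+\rho M_1(t')\big)\le C'bM_1(t')^\vartheta.$$
Suppose that $|g(x)|$ exceeds the last quantity. Then $f$ has constant sign on $B_{2\rho}(x)$, and $|f|\ge|g(x)|$ there. The rescaled estimate (2.4), applied to $\pm\bar U$, gives $|g(x)|\le C\rho^{-sp}\le CM_1(t')^\vartheta$. In either case,
$$M_0(t)\le CM_1(t')^\vartheta.$$

Interior interpolation between $C^0$ and $C^k$ gives $M_2(t)\le C_kT_0^{2/k}M_0(t')$. Using an intermediate radius, we obtain
$$M_2(t)\le C_kT_0^{2/k}M_2(t')^\vartheta.$$
Apply this $l$ times, with equally spaced radii between $3/4$ and $7/8$. The result is
$$H\le C_{k,l}\,T_0^{\frac2{k(1-\vartheta)}+\vartheta^l}.$$
Taking $k$ and $l$ large proves (5.2).

It now suffices to prove the asserted estimates with $CH^C$ in place of $C_\epsilon T_0^\epsilon$, where $C$ is independent of $b$ and $T_0$.

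**Step 2: a positive zeroth-order term.** We have $|f|\le CbH$ on $B_{3/4}$. Proposition 10 with $\theta=\alpha$, applied to $\bar U$, gives
$$[U]_{C^\alpha(B_{1/2})}\le C(bH)^{1/(p-1)}.\tag{5.3}$$
Put $\rho_1=c_1H^{-1/\alpha}$, with $c_1\le1/64$ small. We claim that, for $x\in B_{1/2}$, $|t|\le1$ and $\rho\le\rho_1$,
$$\partial_t\mathcal F_\rho(x,t)\ge c\,bH^{-Q/\alpha},\qquad|\nabla_x\mathcal F_\rho(x,t)|\le CbH\rho^{-sp-d_n}.\tag{5.4}$$

For the first bound, write
$$\partial_t\mathcal F_\rho(x,t)=2(p-1)\int|t-U(y)|^{p-2}K_\rho(x,y)\,dy.$$
The region $|y|\ge1$ contributes at least $cb-C$. This suffices if $b$ exceeds a large constant. Otherwise (5.3) gives $[U]_{C^\alpha(B_{1/2})}\le CH$. Choose $y_1\in B_{1/8}$ with $|U(y_1)-t|\ge c_0/3$. If $c_1$ is small, then $|U-t|\ge c_0/6$ on $B_{4\rho_1}(y_1)$. At least half of this ball lies outside $B_{2\rho}(x)$, and $K_\rho(x,\cdot)\ge c$ on that part. This proves the first bound.

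For the second bound, the region $|y|<1$ contributes at most $C\rho^{-sp-d_n}$. By (2.1), the region $|y|\ge1$ contributes $-2\nabla g(x)+O(b)$.

**Step 3: the Lipschitz bound.** Let $\|a\|$ be so small that $\exp(\tau\log a)\in B_{1/4}$ for $0\le\tau\le1$. For $x\in B_{1/4}$, the curve $\tau\mapsto\exp(\tau\log a)x$ joins $x$ to $ax$ within $B_{1/2}$. Its Euclidean length is at most $C\|a\|$.

Use the notation of §3.1, and put $S(t)=\sup_{B_t}w_+$. Take
$$\tfrac18\le t<t'\le\tfrac14,\qquad\rho\le\min\{\rho_1,(t'-t)/4\},\qquad k>0.$$
Apply (3.2) with $\Lambda=\rho$ and
$$\psi(x)=\frac{2S(t')}{t'-t}(|x|-t)_+,\qquad\varphi=(w-k-\psi)_+\mathbf 1_{B_{t'}}.$$
The function $\varphi$ vanishes outside $B_{(t+t')/2}$. So only pairs of points in $B_{t'}$ contribute to $I$. By (3.3), (2.1) and (5.3),
$$I_-\le CbH\,d^{\,\alpha(p-2)+1}\frac{S(t')}{t'-t}\big(\varphi(x)+\varphi(y)\big)K^\rho.$$
On $\{\varphi>0\}$ we have $w>k$. Thus (3.2), (5.1) and (5.4) give
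$$\Big(c\,bH^{-Q/\alpha}k-CbH\rho^{-sp-d_n}\|a\|-CbH\rho^{1-\alpha}\frac{S(t')}{t'-t}\Big)\int\varphi\le0.$$
Whenever the bracket is positive, $\varphi\equiv0$ and hence $S(t)\le k$. The factor $b$ cancels, and we obtain
$$S(t)\le CH^{1+Q/\alpha}\Big(\rho^{1-\alpha}\frac{S(t')}{t'-t}+\rho^{-sp-d_n}\|a\|\Big).$$
Choose $\rho=c\big((t'-t)H^{-1-Q/\alpha}\big)^{1/(1-\alpha)}$ with $c$ small. This satisfies the restrictions on $\rho$, and gives
$$S(t)\le\tfrac12S(t')+CH^C(t'-t)^{-C}\|a\|.$$
By the iteration lemma, $S(1/8)\le CH^C\|a\|$.

For $x,y\in B_{1/8}$, take $a=xy^{-1}$. This is a conjugate of $y^{-1}x$ by $y$, so $\|a\|\asymp\|y^{-1}x\|$. If $\|a\|$ is not small, use $|U|\le1$. Interchanging $x$ and $y$ as needed, we conclude that
$$|U(x)-U(y)|\le CH^C\|y^{-1}x\|\le CH^Cd(x,y)\qquad(x,y\in B_{1/8}).\tag{5.5}$$

**Step 4: the gradient when $sp<p-2$.** Take $\rho=\rho_1$. By (5.5), the equation holds pointwise in $B_{1/16}$, with continuous and absolutely convergent terms:
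$$2\int J\big(U(x)-U(xh)\big)K^\rho(e,h)\,dh+\mathcal F_\rho(x,U(x))=0.$$
Let $Y$ be the right-invariant field that equals $X_j$ at $e$. By Rademacher's theorem, $U$ is differentiable almost everywhere in $B_{1/8}$. Differentiate the equation along $Y$ at a point of differentiability. The difference quotients of the integrand are bounded by $CH^C|h|^{p-2-Q-sp}\mathbf 1_{B_{2\rho}}(h)$, which is integrable because $sp<p-2$. Dominated convergence gives
$$A(x)\,YU(x)=\int\mathcal K(x,y)\,YU(y)\,dy-(Y_x\mathcal F_\rho)(x,U(x)),\tag{5.6}$$
where
$$\mathcal K=2(p-1)|DU|^{p-2}K^\rho,\qquad A(x)=\int\mathcal K(x,y)\,dy+\partial_t\mathcal F_\rho(x,U(x))\ge c\,bH^{-Q/\alpha}.$$

Since $\gamma\le\min\{1,p-2\}$, we have
$$\big||\xi|^{p-2}-|\xi'|^{p-2}\big|\le C(|\xi|+|\xi'|)^{p-2-\gamma}|\xi-\xi'|^\gamma.\tag{5.7}$$
Let $x,x'\in B_{1/16}$ and $r=d(x,x')$. Both $\mathcal K(x,\cdot)$ and $\mathcal K(x',\cdot)$ are supported in $B_{1/8}$. For $d(x,y)\ge2r$, (5.5) and (5.7) give
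$$|\mathcal K(x,y)-\mathcal K(x',y)|\le CH^Cr^\gamma\,d(x,y)^{p-2-\gamma-Q-sp}.$$
The integrals of both kernels over $B_{2r}(x)$ are at most $CH^Cr^{p-2-sp}$. Since $\gamma<p-2-sp$, it follows that
$$\int\mathcal K(x,y)\,dy\le CH^C,\qquad\int|\mathcal K(x,y)-\mathcal K(x',y)|\,dy\le CH^Cr^\gamma.$$

Next split $\mathcal F_\rho$ at $|y|=1$, as in Step 2. Using $\|g\|_{C^2(B_{3/4})}\le bH$, we get on $B_{1/2}\times[-1,1]$
$$|\partial_t\mathcal F_\rho|+|\nabla_x\mathcal F_\rho|+|\nabla_x\partial_t\mathcal F_\rho|+|\nabla_x^2\mathcal F_\rho|\le CbH^C.$$
By (5.7), $\partial_t\mathcal F_\rho$ is also $\gamma$-Hölder in $t$, with constant $CbH^C$.

Since $|YU|\le CH^C$ a.e. in $B_{1/8}$, both $A$ and the right side of (5.6) have $C^\gamma(B_{1/16})$ norm at most $CbH^C$. Divide by $A$; the factor $b$ cancels again. Thus $YU$ agrees a.e. with a function of $C^\gamma$ norm at most $CH^C$. The right-invariant fields form a smooth frame and $U$ is locally Lipschitz, so the lemma follows. ∎

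**Proof of Theorem 2.** Assume (N) with $\mu=0$. Put $E=d_n+2$. For $x_0\in B_1$, let
$$m(r)=\sup_{B_r(x_0)}|u-u(x_0)|.$$
Let $\rho=\rho(x_0)$ be the largest number in $\{8^{-i}:i\ge0\}$ such that $m(\rho/8)>2(\rho/8)^E$. If there is no such number, put $\rho=0$. Since $m(1)\le2$, we have $m(8^{-i})\le2\cdot8^{-iE}$ whenever $8^{-i}\ge\rho$. Hence
$$|u(x_0h)-u(x_0)|\le C|h|^E\le C|h|^2\|h\|\qquad(\rho/16\le|h|\le2).\tag{5.8}$$

If $\rho>0$, put
$$U(x)=\frac{u(x_0\delta_\rho x)-u(x_0)}{2\rho^E}.$$
It satisfies the hypotheses of Lemma 12, with $c_0=8^{-E}$ and $T_0=C\rho^{-E(p-1)}$. Choose $\epsilon=1/(E(p-1))$, so that $T_0^\epsilon\le C/\rho$. Since $\|\delta_{1/\rho}h\|\le\rho^{-d_n}\|h\|$, we obtain
$$|u(x_0h)-u(x_0)|\le C\rho^{E-1-d_n}\|h\|=C\rho\|h\|\qquad(|h|<\rho/16).\tag{5.9}$$
Estimates (5.8) and (5.9) prove (a).

Now let $sp<p-2$. If $\rho(x_0)=0$, then (5.8) shows that $u$ is differentiable at $x_0$ with zero derivative. If $\rho(x_0)>0$, Lemma 12 shows that $u$ is $C^1$ near $x_0$, and
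$$|X_ju(x_0h)-X_ju(x_0)|\le C\rho^{E-1-d_j-\gamma}|h|^\gamma\le C|h|^\gamma\qquad(|h|<\rho/16).\tag{5.10}$$
In both cases $|X_ju(x_0)|\le C\rho(x_0)$.

Let $x,y\in B_1$. If $d(x,y)<\max\{\rho(x),\rho(y)\}/16$, use (5.10). Otherwise
$$|X_ju(x)|+|X_ju(y)|\le C\big(\rho(x)+\rho(y)\big)\le Cd(x,y).$$
This proves (b). ∎

## 6. Proofs of Theorem 1 and the corollaries

**Proof of Theorem 1.** If $\theta<1$ and $\theta(p-1)\le sp$, use Proposition 10 with $\alpha=\theta$. If $\theta>1$ and $sp>p-2$, use Proposition 11.

In every remaining case $\theta(p-1)>sp$. The exponent in the definition of $[\mu]_\theta$ then exceeds $Q$, and covering by small balls shows that $\mu=0$. If $sp>p-2$, Proposition 11 with $\theta=2$ gives the Lipschitz estimate. If $sp\le p-2$, then $p>2$, and the Lipschitz estimate follows from Theorem 2(a). ∎

**Proof of Corollary 3.** We begin with (b). Sufficiency follows from Theorem 1. Conversely, let $u\in C^\theta_{\rm loc}(\Omega)$. For $x_0$ in a compact subset and small $r$, put
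$$v(x)=r^{-\theta}\big(u(x_0\delta_rx)-u(x_0)\big).$$
Since $\theta(p-1)<sp$, both $\sup_{B_2}|v|$ and $T(v)$ are bounded uniformly in $x_0$ and $r$. By (2.2) and (2.4), $\mu(B_r(x_0))\le Cr^{Q-sp+\theta(p-1)}$.

The regularity assertions in (a) follow from (1.1) and Theorem 1. For optimality, let $\theta_q<1$. For any $F\in L^q(B_2)$, minimize $\frac1p[v]^p-\int Fv$ over functions $v\in W$ that vanish outside $B_2$. Such functions satisfy $\|v\|_p\le C[v]$, so the functional is coercive by Lemma 5. Its minimizer solves $Lu=F$ in $B_2$.

If $q<\infty$, take $F(x)=|x|^{-Q/q}\log^{-2}(4/|x|)$. Then $F\in L^q(B_2)$, and
$$\int_{B_r}F\ge c\,r^{Q-Q/q}\log^{-2}(8/r).$$
By (b), $u\notin C^\theta_{\rm loc}(B_2)$ for any $\theta>\theta_q$.

If $q=\infty$, take $F=\mathbf 1_{B_1}$. Suppose that $u\in C^\theta_{\rm loc}(B_2)$ with $\theta(p-1)>sp$. Then $Lu=2\int J(Du)K\,dy$ converges absolutely and is continuous in $B_2$. This is impossible, since $\mathbf 1_{B_1}$ has no continuous representative. ∎

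**Proof of Corollary 4.** Theorem 1 gives $\sup_{B_r}u\le\inf_{B_r}u+Cr^\alpha\mathcal A$. Bound $\mathcal A$ by Proposition 8(ii), and use $\inf_{B_{1/2}}u\le\inf_{B_r}u$. ∎
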